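# The Harris criterion for the Ising model above four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ferromagnetic Ising model on $\mathbb Z^d$ with independent, bounded, quenched random couplings, in the regime of weak disorder. Bond dilution is included. The underlying pure model is either sufficiently spread-out, in any dimension $d\ge5$, or nearest-neighbour, in high dimension. We prove that the disorder does not change the susceptibility exponent: the averaged susceptibility diverges like $(\beta_c-\beta)^{-1}$, and the quenched susceptibility stays close to it in probability. We also show that the specific heat is bounded and that critical correlations decay polynomially.

The proof adapts the scheme used by Magnen and Unterberger for the KPZ equation in $d\ge3$. The two-point function is treated as a random resolvent. Its average is renormalized scale by scale, and disorder pairings between two propagators are shown to be irrelevant by power counting. A small field/large field decomposition, based on Talagrand's inequality, controls the rare regions that are locally ordered.

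**Contents.** 0. Introduction. 1. Backbone representation. 2. Multi-scale analysis and power-counting. 3. Renormalization. 4. Final bounds. 5. Appendix. The pure models.

## 0. Introduction

A magnet with frozen impurities is described by an Ising model with random couplings. Harris [Har] gave a scaling argument that predicts when weak randomness of this kind changes the critical exponents.

Above four dimensions, the pure model at distance $t$ from its critical point has correlation length $\xi\approx t^{-1/2}$. If the couplings have variance $\kappa$, their average over a box of side $\xi$ fluctuates by $\sqrt\kappa\,\xi^{-d/2}$. Dividing by $t$ gives the effective strength of the disorder at scale $\xi$,
$$\sqrt\kappa\;\xi^{(4-d)/2}.$$
It vanishes at large scales when $d>4$. The disordered model should therefore keep the mean-field exponents, up to a shift of the critical point.

*We prove this prediction for the susceptibility exponent $\gamma=1$, at a fixed strength of the disorder.*

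\* \* \*

For the pure model, mean-field behaviour in $d>4$ is classical. It follows from the infrared bound [FSS] and from random current inequalities [Aiz, AG]. Spread-out models have been treated by the lace expansion [Sak], and recently by a random walk method [DMPS]. These works concern translation-invariant couplings.

Random couplings destroy both translation invariance and reflection positivity. They also create arbitrarily large regions that are locally below their critical temperature [Gri].

In the disordered case, Chayes, Chayes, Fisher and Spencer [CCFS] proved the bound $\nu\ge2/d$ for a finite-size correlation length. Irrelevance of weak disorder has been established for pinning models [Ale, Ton] and for quasi-periodic couplings in the planar Ising model [GM]. We know of no earlier determination of the susceptibility exponent for an Ising model on $\mathbb Z^d$, $d\ge2$, with i.i.d. random couplings.

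\* \* \*

**The model.** Let $D$ be a symmetric probability on $\mathbb Z^d$ with $D(0)=0$, supported in $\{|x|\le L\}$. Here $|\cdot|$ is the sup norm. The *edges* are the pairs $e=\{u,v\}$ with $D(u-v)>0$. We have two examples in mind:

- the *nearest-neighbour* model, where $D$ is uniform on the $2d$ neighbours of $0$;
- the *spread-out* model, where $D$ is uniform on $\{0<|x|\le L\}$.

Let $(\omega_e)$ be i.i.d. with values in $[0,K]$, mean $1$ and variance $\kappa$. In a finite volume with free boundary conditions, the spins have weight
$$\exp\Big(\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v\Big),\qquad J_{uv}=\beta D(u-v)\,\omega_{uv}.$$
Let $G_\beta(x,y)$ be the infinite-volume limit of $\langle\sigma_x\sigma_y\rangle$. With $\mathbb E$ the average over $\omega$, put
$$\chi_x=\sum_yG(x,y),\qquad \bar G(x)=\mathbb E\,G(0,x),\qquad\bar\chi=\mathbb E\chi_0,\qquad \beta_c=\sup\{\beta:\bar\chi(\beta)<\infty\}.$$
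A superscript $\mathrm p$ refers to the pure model, $\omega\equiv1$.

**Theorem 0.1 (Main Theorem).** *Fix $\delta\in(0,1/6)$ and $K\ge1$. Consider the nearest-neighbour model with $d\ge d_0(\delta)$, or the spread-out model with $d\ge5$ and $L\ge L_0(d,\delta)$. There exist $\kappa_0,c,C>0$ such that, if $\kappa\le\kappa_0$, then $\beta_c\le2$ and the following hold for all $\beta<\beta_c$, $x\in\mathbb Z^d$ and $t\ge1$.*

1. *The averaged susceptibility satisfies*
$$\frac1{\beta_c-\beta}\le\bar\chi(\beta)\le\frac2{\beta_c-\beta}.$$
2. *The quenched susceptibility satisfies*
$$\operatorname{Var}(\chi_0/\bar\chi)\le C\kappa^c,\qquad \mathbb P[\chi_0>t\bar\chi]\le Ce^{-t^c}.$$
3. *The quenched two-point function satisfies, also at $\beta=\beta_c$,*
$$\mathbb P\big[G(0,x)>t(1+|x|)^{-(1-\delta)(d-2)}\big]\le Ce^{-t^c}.$$
4. *The specific heat is bounded: with $\sigma_{\{u,v\}}=\sigma_u\sigma_v$,*
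$$\sum_{e\ni0}\sum_f\mathbb E\big[J_eJ_f\langle\sigma_e;\sigma_f\rangle\big]\le C.$$

By 1 and 2, $\chi_0(\beta_c)=\infty$ with probability at least $1-4C\kappa^c$. Thus $\beta_c$ is also the point at which the quenched susceptibility diverges.

*Remark.* The exponent in 1 is exact. The exponent in 3 falls short of the expected value $d-2$ by the factor $1-\delta$. We do not treat the side $\beta>\beta_c$, nor the nearest-neighbour model for $5\le d<d_0$.

The proof uses only two properties of the pure model. Let $\epsilon=\epsilon(\delta)$ be the constant defined in section 2; it does not depend on $d$ or $D$.

- **(H1)** $(G^{\mathrm p}_\beta*D*G^{\mathrm p}_\beta)(0)\le\epsilon/4$ for all $\beta<\beta^{\mathrm p}_c$.
- **(H2)** There is $\beta_0<\beta_c^{\mathrm p}$ such that $\hat D(\theta)\hat G^{\mathrm p}_{\beta_0}(\theta)\le\frac13\chi^{\mathrm p}(\beta_0)$ for all $\theta\in[-\pi,\pi]^d$ with $|\theta|\ge1$.

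The conclusions hold for every $D$ satisfying (H1) and (H2) in dimension $d\ge5$.

\* \* \*

The *scheme of proof* comes from Magnen and Unterberger [MU], who build on Iagolnitzer and Magnen [IM]. They study the resolvent of the heat operator in a weak random potential, and their analysis has three parts.

- Only the two-point function is renormalized.
- Pairings between two propagators are irrelevant above the critical dimension.
- The resolvent is expanded where the field is small, and crude bounds are set against small probabilities where it is large.

Sections 2–4 carry out this programme for the Ising model, with three substitutions. The argument of [MU] relies on causality. Here the part of a path already explored is *negatively correlated* with the remaining part, which gives a closed inequality for $\bar G$ (Lemma 1.3). The cluster expansions are replaced by concentration inequalities. The crude large field bound is $G\le1$.

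Some ingredients come from elsewhere. The backbone representation is due to [Aiz, AF], and Lemma 1.2 is of Simon–Lieb type [Sim, Lie]. Deducing decay from differential inequalities through an effective random walk is the strategy of [DMPS]. Comparing a Green function with its mean by resampling is familiar from stochastic homogenization [GO].

The plan is as follows. Section 1 derives the correlation inequalities. Section 2 bounds $\bar G$, assuming a lower bound on the growth of $\bar\chi$. Section 3 derives that lower bound from moment estimates on $G$. Section 4 proves the moment estimates and closes the argument. The appendix checks (H1) and (H2).

*Notations.*

1. We write $\langle x\rangle=1+|x|$, $a=(1-\delta)(d-2)$ and $g(x)=\langle x\rangle^{-a}$. Note that $a>d/2$.
2. Two-point functions and couplings are viewed as symmetric matrices. Inequalities between matrices are entrywise, and $(u,v)$ denotes an oriented edge.
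3. A superscript $\setminus S$ means that the edges of $S$ are deleted.
4. $\|\cdot\|_p$ is the $L^p(\mathbb P)$ norm. Constants $c,C$ may change from line to line. They never depend on $\beta$, $\kappa$, $x$ or the volume.

## 1. Backbone representation

We use three standard facts.

- *Griffiths inequalities.* Each $\langle\sigma_A\rangle$ lies in $[0,1]$ and is nondecreasing in each coupling.
- *Four-point bounds* [Leb, Aiz]. For any nonnegative couplings,
$$0\le G(x,u)G(v,y)+G(x,v)G(u,y)-\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle\le2\sum_wG(x,w)G(y,w)G(u,w)G(v,w).\tag{1.1}$$
- *FKG inequality.* Nondecreasing functions of independent variables are positively correlated.

Consider a finite graph, possibly with parallel edges, and order its edges. Put $t_e=\tanh J_e$ and
$$Z(A)=\sum_{F:\,\partial F=A}\ \prod_{e\in F}t_e,\qquad Z=Z(\emptyset).$$
Here $\partial F$ is the set of vertices of odd degree in the edge set $F$. The high-temperature expansion reads $\langle\sigma_A\rangle=Z(A)/Z$.

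Explore $F$ from a vertex $x$ as follows. At the current vertex, inspect in order the incident edges not yet inspected, and cross the first one that belongs to $F$. A path $\gamma$ obtained in this way is a *backbone*. It determines the set $\bar\gamma$ of inspected edges, and the exploration of $F$ begins with $\gamma$ exactly when $F\cap\bar\gamma=\gamma$. Define
$$\rho(\gamma)=\frac{Z^{\setminus\bar\gamma}}Z\prod_{e\in\gamma}t_e.$$

Suppose $\partial F=\{x\}\triangle\{y_1\}\triangle\dots\triangle\{y_k\}$. By parity, the exploration cannot get stuck before it reaches some $y_i$. Those $F$ whose exploration begins with a backbone $\gamma$ from $x$ to $z$ contribute
$$\rho(\gamma)\,\langle\sigma_z\sigma_{y_1}\cdots\sigma_{y_k}\rangle^{\setminus\bar\gamma}\tag{1.2}$$
to $\langle\sigma_x\sigma_{y_1}\cdots\sigma_{y_k}\rangle$. In particular $G(x,y)=\sum_{\gamma:x\to y}\rho(\gamma)$, where the sum is over backbones stopped at their first visit to $y$.

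**Lemma 1.1.** *If $f\notin\gamma$, then $\rho(\gamma)$ is nonincreasing in $J_f$.*

**Proof.** For $f=\{u,v\}$ we have $Z=Z^{\setminus f}(1+t_fG^{\setminus f}(u,v))$. Hence $\partial_{t_f}\log Z$ is nonnegative, and by Griffiths it can only decrease when other edges are deleted. So $\partial_{t_f}\log Z^{\setminus\bar\gamma}\le\partial_{t_f}\log Z$, the left side being $0$ if $f\in\bar\gamma$. ∎

**Lemma 1.2 (resolvent inequality).** *Let $G,G'$ be the two-point functions of nonnegative couplings $J,J'$. Then*
$$G'\le G+G\,(J'-J)_+\,G'.\tag{1.3}$$
*Moreover, let $\mathcal H=\mathcal H_1\sqcup\mathcal H_2$ be a set of edges, and put*
$$A^i_x(v)=\delta_{xv}+\sum_{u:\{u,v\}\in\mathcal H_i}G(x,u)J_{uv}.$$
*Then*
$$G(x,y)\le\sum_{v,v'}A^1_x(v)\,G^{\setminus\mathcal H}(v,v')\,A^2_y(v').\tag{1.4}$$

**Proof.** By monotone limits we may work in finite volume. Replacing $J$ by $J\wedge J'$ decreases $G$, so we may assume $J\le J'$. Realize $J'$ by adding new parallel edges with couplings $J'-J$, and put the new edges first in the order.

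By Lemma 1.1, the backbones from $x$ to $y$ that use no new edge contribute at most $G(x,y)$ to $G'(x,y)$.

For any other backbone, let $(u,v)$ be the first new edge that it crosses. New edges are inspected first, so this crossing takes place at the first visit to $u$. The preceding part $\gamma$ is therefore a backbone $x\to u$ of the old graph. By (1.2), Lemma 1.1 and Griffiths, the configurations that begin with $\gamma$ followed by $(u,v)$ contribute at most
$$\rho(\gamma)\,(J'-J)_{uv}\,G'(v,y),$$
where $\rho$ is computed with $J$. Summing over $\gamma$ and $(u,v)$ gives (1.3).

Let $J_i$ be the restriction of $J$ to $\mathcal H_i$. The transpose of (1.3) gives $G\le(1+GJ_1)G^{\setminus\mathcal H_1}$. By (1.3) and Griffiths, $G^{\setminus\mathcal H_1}\le G^{\setminus\mathcal H}(1+J_2G)$. Together these give (1.4). ∎

We now average over the disorder. Let
$$b_w=\sum_{(u,v)}G(w,u)D(u-v)\omega_{uv}G(v,w),\qquad \bar b=(\bar G*D*\bar G)(0).$$
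Derivatives in $\beta$ are understood almost everywhere.

**Lemma 1.3 (averaged inequalities).**

*(i) $\bar G_\beta\le G_\beta^{\mathrm p}$. For $\beta<\beta_c^{\mathrm p}$, $\bar G_\beta\to G^{\mathrm p}_\beta$ in $\ell^1$ as $\kappa\to0$.*

*(ii) On $[0,\beta_c)$, the map $\beta\mapsto\bar G_\beta\in\ell^1$ is locally Lipschitz, and*
$$\partial_\beta\bar G\le\bar G*D*\bar G,\qquad 1/\bar\chi(\beta)\le\beta_c-\beta.\tag{1.5}$$

*(iii) On the same interval,*
$$\partial_\beta\bar\chi\ge\bar\chi^2-\mathbb E[\chi_0^2b_0].\tag{1.6}$$

**Proof.** Work first in a finite volume $\Lambda$. For $e=\{u,v\}$,
$$\partial_{J_e}G(x,y)=\frac{1-t_e^2}{(1+t_eG^{\setminus e}(u,v))^2}\,\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle^{\setminus e}.\tag{1.7}$$

(i) By (1.7), $G$ is concave in each coupling separately. Jensen's inequality, applied one edge at a time, gives $\bar G\le G^{\mathrm p}$. For each $\Lambda$, the averaged two-point function in $\Lambda$ tends to the pure one as $\kappa\to0$, and it is a lower bound for $\bar G$. This gives pointwise convergence, and dominated convergence gives convergence in $\ell^1$.

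(ii) The prefactor in (1.7) is at most $1$, and the second factor is independent of $\omega_e$. Hence
$$\partial_\beta\mathbb EG(x,y)\le\sum_{e=\{u,v\}}D(u-v)\,\mathbb E\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle^{\setminus e}.$$
In the graph without $e$, expand $\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle$ by (1.2), stopping the backbone when it first reaches $\{y,u,v\}$. The backbones ending at $y$ contribute at most $G(x,y)G(u,v)$, which is the subtracted term. So, in that graph,
$$\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle\le\sum_{\gamma:x\to u}\rho(\gamma)G^{\setminus\bar\gamma}(v,y)+\sum_{\gamma:x\to v}\rho(\gamma)G^{\setminus\bar\gamma}(u,y).$$

Condition on the couplings of the edges of $\gamma$. The factor $G^{\setminus\bar\gamma}$ does not depend on them. In the remaining couplings, $G^{\setminus\bar\gamma}$ is nondecreasing, while $\rho(\gamma)$ is nonincreasing by Lemma 1.1. The FKG and Griffiths inequalities give
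$$\mathbb E\big[\rho(\gamma)G^{\setminus\bar\gamma}(v,y)\big]\le\mathbb E\rho(\gamma)\cdot\mathbb EG(v,y).$$
Summing over $\gamma$ and $e$, we obtain the matrix inequality
$$\partial_\beta\mathbb EG_\Lambda\le(\mathbb EG_\Lambda)\,D\,(\mathbb EG_\Lambda).$$

The largest row sum $Y$ of $\mathbb EG_\Lambda$ thus satisfies $Y'\le Y^2$. Letting $\Lambda\uparrow\mathbb Z^d$ gives, for $b\le s$,
$$1/\bar\chi(s)\ge1/\bar\chi(b)-(s-b).\tag{1.8}$$
This implies the second inequality in (1.5). The first one, and the Lipschitz property, follow by passing to the limit in the integrated matrix inequality.

(iii) By (1.1),
$$\partial_\beta G(0,y)\ge\sum_{(u,v)}G(0,u)D(u-v)\omega_{uv}G(v,y)-\sum_wG(0,w)\,b_w\,G(w,y).$$
Move the last sum to the left, integrate in $\beta$, and let $\Lambda\uparrow\mathbb Z^d$ by monotone convergence. Then average and sum over $y$. By FKG, the first sum gives at least $\bar\chi^2$. By translation invariance, the second gives
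$$\sum_w\mathbb E[G(0,w)b_w\chi_w]=\mathbb E[\chi_0^2b_0].\qquad∎$$

Put $F_j=\bar G*(D*\bar G)^{*j}$. By (1.5), $\partial_\beta F_j\le(j+1)F_{j+1}$. Iterating this gives, for $l<n$ and $b\le\beta<\beta_c$, with $\tau=\beta-b$,
$$F_l(\beta)\le\sum_{j=l}^{n-1}\binom jl\tau^{j-l}F_j(b)+n\binom{n-1}l\int_b^\beta(\beta-s)^{n-1-l}F_n(s)\,ds.\tag{1.9}$$

If $\tau\bar\chi(b)<1$, then (1.8) gives $(\beta-s)\bar\chi(s)\le\tau\bar\chi(b)$. For $l=0$, the integral term then tends to $0$ in $\ell^1$ as $n\to\infty$, and
$$\bar G_\beta\le\sum_{j\ge0}\tau^jF_j(b).\tag{1.10}$$

If $\bar G_b$ has a finite exponential moment, so does this series. Any $\beta<\beta_c$ is reached from $0$ in finitely many such steps. Therefore *$\bar G_\beta$ decays exponentially for every $\beta<\beta_c$*. This applies to the pure model as well.

## 2. Multi-scale analysis and power-counting

Fix an integer $r\ge100$ such that $\log(r/2)\ge(1-\delta/2)\log(11r)$, and set
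$$N=7r^2,\qquad\epsilon=\frac1{8N}.$$
By (H2) and Lemma 1.3 (i), we may take $\kappa$ so small that
$$\hat D(\theta)\hat{\bar G}_{\beta_0}(\theta)\le\tfrac12\bar\chi(\beta_0)\qquad(|\theta|\ge1).\tag{2.1}$$

**Proposition 2.1 (first power-counting estimate).** *There is $C_1=C_1(\delta,D,\beta_0)$ with the following property. If $\beta<\beta_c$ and*
$$\partial_s\bar\chi\ge(1-\epsilon)\bar\chi^2\quad\text{on }[0,\beta],\tag{2.2}$$
*then $\bar G_\beta\le C_1g$.*

**Proof.** If $\beta\le\beta_0$, then $\bar G_\beta\le G^{\mathrm p}_{\beta_0}$, which decays exponentially. Assume $\beta>\beta_0$.

**A. The renormalization map.** Define
$$X_k=\bar\chi(\beta_k),\qquad \beta_{k+1}=\beta_k+\frac{1-1/N}{X_k}.$$
By (1.5), $\beta_k<\beta_c$. Introduce the symmetric probabilities
$$\mu_k=\frac{\bar G_{\beta_k}}{X_k},\qquad P_k=D*\mu_k,\qquad\nu_k=\frac1N\sum_{j\ge0}\Big(1-\frac1N\Big)^j\mu_k*P_k^{*j}.$$
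Then
$$\hat\nu_k=\frac{\hat\mu_k}{1+(N-1)(1-\hat P_k)}.\tag{2.3}$$
By (1.10),
$$\bar G_s\le NX_k\nu_k\quad(s\le\beta_{k+1}),\qquad X_k\le N^kX_0.\tag{2.4}$$
If $\beta_{k+1}\le\beta$, then (2.2) gives $1/X_{k+1}\le(1/N+\epsilon)/X_k$. Hence
$$\mu_{k+1}\le\tfrac98\nu_k,\qquad\|\mu_{k+1}-\nu_k\|_{\ell^1}\le\tfrac14.\tag{2.5}$$
In steps B–D, $k$ ranges over the indices with $\beta_k\le\beta$.

**B. Spreading.** We claim that $\hat P_k(\theta)\le\frac12$ whenever $|\theta|\ge r^{-k}$. For $k=0$ this is (2.1).

Assume the claim for $k$, and let $|\theta|\ge r^{-k-1}$. There is an integer $1\le n\le r$ with $r^{-k}\le|n\theta|\le\pi$. Since $1-\cos n\phi\le n^2(1-\cos\phi)$, we get $1-\hat P_k(\theta)\ge1/(2r^2)$. By (2.3), $|\hat\nu_k(\theta)|\le\frac14$. By (2.5), $|\hat\mu_{k+1}(\theta)|\le\frac12$, which gives the claim for $k+1$.

**C. Uniform bound.** Let
$$T_k=\nu_k^{*2d}(0)=(2\pi)^{-d}\int\hat\nu_k^{2d}.$$
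This is the maximum of $\nu_k^{*2d}$. By step B and (2.3), $|\hat\nu_k|\le2|\hat\mu_k|/N$ on $\{|\theta|\ge r^{-k}\}$. On the complement, use $|\hat\nu_k|\le1$. Together with (2.5), this gives
$$T_{k+1}\le\Big(\frac2N\Big)^{2d}\mu_{k+1}^{*2d}(0)+r^{-(k+1)d}\le\Big(\frac9{4N}\Big)^{2d}T_k+r^{-(k+1)d}.$$
Since $T_0\le1$ and $(9/4N)^{2d}\le r^{-d}/2$, induction gives $T_k\le2r^{-kd}$.

Put $n=2d-1$. For $\beta_k\le s\le\beta_{k+1}\wedge\beta$, we obtain from (2.4) and (2.2)
$$\|F_n(s)\|_{\ell^\infty}\le2(NX_k)^{n+1}r^{-kd},\qquad\beta-s\le2/X_k.\tag{2.6}$$

**D. Tails.** Choose $\xi_0$ so that $\sum_x\mu(x)(\cosh(x_i/\xi_0)-1)\le1$ for every coordinate $i$, both for $\mu=\mu_0$ and for $\mu=D$. Since $\mu_0\le G^{\mathrm p}_{\beta_0}$, this choice is independent of the disorder. Let $\xi_k=\xi_0(16N)^{k/2}$. We show by induction that $\mu_k$ satisfies the same bound with $\xi_k$ in place of $\xi_0$.

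The function $(\cosh z-1)/z^2$ increases with $|z|$. So, at parameter $1/\xi_{k+1}$, the moment generating functions of $\mu_k$ and $D$ are at most $1+1/(16N)$. That of $P_k$ is at most $1+3/(16N)$. Summing the geometric series gives
$$\sum_x\nu_k(x)\cosh(x_i/\xi_{k+1})\le\tfrac{17}{13}.\tag{2.7}$$
By (2.5), the bound for $\mu_{k+1}$ follows.

**E. Conclusion.** Given $x$, let $j$ be the largest integer with $(16N)^{j/2}\le\langle x\rangle^{1-\delta/2}$. Apply (1.9) with $l=0$, $n=2d-1$ and $b=\beta_j\wedge\beta$.

By (2.4) and (2.7), the finite sum, evaluated at $x$, is at most
$$CN^{2dj}e^{-|x|/\xi_{j+1}}\le C\langle x\rangle^Ce^{-c\langle x\rangle^{\delta/2}}.$$
By (2.6), the integral is at most
$$C\sum_{k\ge j}X_kr^{-kd}\le C(7r^{2-d})^j\le C(r/2)^{-(d-2)j}.$$
Since $\sqrt{16N}\le11r$, the choice of $r$ bounds this by $C\langle x\rangle^{-(1-\delta/2)^2(d-2)}\le Cg(x)$. ∎

## 3. Renormalization

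The averaged propagator $\bar G$ contains all self-energy corrections, including the shift of the critical point. We now estimate what is left when $G$ is replaced by $\bar G$.

Since $a>d/2$, we may fix $m>2$ such that $g\in\ell^{m/(m-1)}$. Put
$$A=\frac{2m}{m-2},\qquad\eta=\frac a{4A(a+3)+6}.$$
Fix $q\ge5$ with $q\eta>d$, and let $p=3q$. Define
$$\Theta(\beta)=\sup_x\frac{\|G(0,x)\|_p}{g(x)}+\frac{\|\chi_0\|_p}{\bar\chi}.$$

The function $\Theta$ is finite and continuous on $[0,\beta_c)$. Indeed, $0\le G\le1$ gives $\|G(0,x)\|_p^p\le\bar G(x)$, which decays exponentially, locally uniformly in $\beta$. It also gives $\|G_{\beta'}(0,x)-G_\beta(0,x)\|_p^p\le|\bar G_{\beta'}(x)-\bar G_\beta(x)|$.

From now on $\beta<\beta_c\wedge3$, so that $J\le3K$.

### 3.1 Two-point function

**Lemma 3.1 (second power-counting estimate).** *We have*
$$\|G(0,x)-\bar G(x)\|_q\le C\kappa^{1/p}\Theta^2g(x),\qquad\|\chi_0-\bar\chi\|_q\le C\kappa^{1/p}\Theta^2\bar\chi.$$

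**Proof.** For a function $Y$ of the disorder, let $Y^e$ be its value when $\omega_e$ is replaced by an independent copy $\omega_e'$. Reveal the couplings one at a time. The martingale increment at $e$ is a conditional expectation of $Y-Y^e$. The Burkholder and Minkowski inequalities therefore give
$$\|Y-\mathbb EY\|_q^2\le C\sum_e\|Y-Y^e\|_q^2.\tag{3.1}$$

By (1.3), with a sum over the two orientations $(u,v)$ of $e$,
$$|G-G^e|(0,x)\le3|\omega_e-\omega_e'|\sum_{(u,v)}\big[G(0,u)G^e(v,x)+G^e(0,u)G(v,x)\big].\tag{3.2}$$
We have $\|\omega_e-\omega_e'\|_p\le C\kappa^{1/p}$. By Hölder's inequality, the $L^q$ norm of (3.2) is at most $C\kappa^{1/p}\Theta^2g(u)g(x-u)$, where $u$ is either endpoint of $e$.

The sum in (3.1) is thus controlled by the diagram in which two propagators are paired at $u$:
$$\sum_ug(u)^2g(x-u)^2\le Cg(x)^2.$$
This bound holds because $2a>d$. It is the form that the Harris criterion takes in the proof, and it gives the first inequality.

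For the second, sum (3.2) over $x$ before taking norms. This gives $\|\chi_0-\chi_0^e\|_q\le C\kappa^{1/p}\Theta^2g(u)\bar\chi$, and $\sum_ug(u)^2<\infty$. ∎

### 3.2 Four-point function

**Lemma 3.2.** *If $\Theta(\beta)\le M_0$, then $\mathbb E[\chi_0^2b_0]\le\big(\bar b+C(M_0)\kappa^{1/p}\big)\bar\chi^2$.*

**Proof.** We have
$$\frac{\chi_0^2b_0}{\bar\chi^2}=\sum_{(u,v)}g(u)D(u-v)g(v)\cdot\frac{\chi_0}{\bar\chi}\cdot\frac{\chi_0}{\bar\chi}\cdot\frac{G(0,u)}{g(u)}\cdot\omega_{uv}\cdot\frac{G(0,v)}{g(v)}.$$
Each of the five random factors is bounded in $L^q$. By Lemma 3.1 and the bound on the variance of $\omega_{uv}$, each lies within $C(M_0)\kappa^{1/p}$ of its mean in that norm. Since $q\ge5$, we may replace them by their means one at a time. The errors are summable because $g\in\ell^2$, and the main term is $\bar b$. ∎

## 4. Final bounds

Lemma 3.1 starts from moments of order $p$ and returns moments of order $p/3$. The resolvent inequality alone cannot repair this loss, because its iteration diverges in a locally ordered region. We recover the lost moments by separating small and large fields.

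### 4.1 Small field/large field edges

We use Talagrand's inequality [Tal, Theorem 4.1.1]. Let $\mathcal A$ be a measurable subset of a finite product of probability spaces. Let $d_T(\omega)$ be the Euclidean distance from $0$ to the convex hull of the vectors $(\mathbf 1_{\omega_e\ne\omega'_e})_e$, $\omega'\in\mathcal A$. Then
$$\mathbb E\,e^{d_T^2/4}\le1/\mathbb P[\mathcal A].\tag{4.1}$$

**Proposition 4.1.** *Let $\beta<\beta_c\wedge3$. Suppose that $\|G(0,x)\|_q\le C_2g(x)$ for all $x$, and that $\|\chi_0\|_q\le C_2\bar\chi$. Then there are $c,C>0$, depending only on $C_2,\delta,D,K$, such that for all $x$ and all $t\ge1$,*
$$\mathbb P[G(0,x)>tg(x)]+\mathbb P[\chi_0>t\bar\chi]\le Ce^{-t^c}.$$
*In particular $\Theta(\beta)\le\Theta_0$, for a constant $\Theta_0\ge2$ with the same dependence.*

**Proof.** Fix $x$. It suffices to prove the bounds in every finite volume $\Lambda$ containing $0$ and $x$. In this proof, $G$ and $\chi_u$ are computed in $\Lambda$, while $\bar\chi$ keeps its infinite-volume value. The hypotheses remain true by Griffiths.

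**A. Good environments.** Put
$$\ell(u)=\langle u\rangle\wedge\langle u-x\rangle,\qquad w(u)=M\ell(u)^\eta,\qquad W(u,v)=w(u)w(v)g(u-v).$$
For an edge $e$, let $\ell_e$ be the smaller value of $\ell$ at its endpoints. Define
$$\mathcal A=\{G\le W,\ \text{ and }\chi_u\le w(u)\bar\chi\text{ for all }u\}.$$
Since $q\eta>d$, Markov's inequality and a union bound give $\mathbb P[\mathcal A]\ge\frac12$ for a large constant $M$.

Fix any environment $\omega$ and let $\Delta=1+d_T(\omega)$. By the definition of $d_T$, there is a finitely supported probability $\pi$ on $\mathcal A$ such that
$$s_e:=\pi[\omega'_e\ne\omega_e]\qquad\text{satisfies}\qquad\sum_es_e^2\le\Delta^2.$$
We write $U\lessapprox V$ if $U\le C\Delta^CV$. By (4.1), it is enough to prove
$$G(0,x)\lessapprox g(x),\qquad\chi_0\lessapprox\bar\chi.$$

Call $e$ a *large field edge* if $s_e>c_*(\Delta\ell_e^\eta)^{-A}$, where $c_*$ is a small constant. Let $\mathcal H$ be the set of these edges. They are sparse:
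$$\sum_{e\in\mathcal H}\ell_e^{-2A\eta}\le c_*^{-2}\Delta^{2A+2}\lessapprox1.\tag{4.2}$$
On the other edges, since $A(m-2)=2m$,
$$\sum_{e\notin\mathcal H}(\ell_e^{2\eta}s_e)^m\le\Delta^2\max_{e\notin\mathcal H}\ell_e^{2m\eta}s_e^{m-2}\le c_*^{m-2}.\tag{4.3}$$

**B. The small field region.** Let $G^0=G^{\setminus\mathcal H}$ in the environment $\omega$, and let $\chi^0_u$ be its row sums.

Apply (1.3) with $J=J(\omega')$, $\omega'\in\mathcal A$, and $J'=J(\omega)\mathbf 1_{\mathcal H^c}$. Bound the two-point function of $\omega'$ by $W$, and its row sums by $w\bar\chi$. The resulting inequalities are linear in the indicators $\mathbf 1_{\omega_e\ne\omega_e'}$, so we may average them under $\pi$. With $\phi_e=3Ks_e\mathbf 1_{e\notin\mathcal H}$, we obtain
$$G^0\le W+W\phi\,G^0,\qquad\chi^0\le w\bar\chi+W\phi\,\chi^0.\tag{4.4}$$

For any function $\psi\ge0$ on edges, Hölder's inequality gives
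$$\sum_{(z,z')}g(u-z)\psi_{zz'}\le C\|\psi\|_{\ell^m},\qquad\sum_{(z,z')}g(u-z)\psi_{zz'}g(z'-v)\le C\|\psi\|_{\ell^m}\,g(u-v).$$
For the second bound, note that one of $|u-z|$ and $|z'-v|$ is at least $(|u-v|-L)/2$.

Take $\psi_{zz'}=w(z)\phi_{zz'}w(z')$. By (4.3), we can choose $c_*$ so that $W\phi W\le W/2$ and $W\phi\,w\le w/2$. The maxima of $G^0/W$ and $\chi^0/(w\bar\chi)$ are finite, because $\Lambda$ is finite. By (4.4), each maximum $y$ satisfies $y\le1+y/2$. Hence
$$G^0\le2W,\qquad\chi^0\le2w\bar\chi.\tag{4.5}$$

**C. Crossing the large field region.** We claim that, for $o\in\{0,x\}$ and every $u$,
$$G(o,u)\lessapprox\langle u-o\rangle^{-a/2-(2A+1)\eta}.\tag{4.6}$$
By the choice of $\eta$, the exponent equals $-a+(2A(a+2)+2)\eta$.

Let $R=\langle u-o\rangle$. Let $n-1$ be the number of large field edges with an endpoint within distance $R$ of $o$. By (4.2), $n\lessapprox R^{2A\eta}$. Fix a large constant $C_0=C_0(L)$. If $R\le C_0n$, then (4.6) follows from $G\le1\le(C_0n/R)^a$.

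Otherwise, the region $\{R/3\le|z-o|\le R/2\}$ contains an annulus of width $cR/n>L$ that meets no large field edge. Apply (1.4) to $G(o,u)$, taking $\mathcal H_1$ and $\mathcal H_2$ to be the large field edges inside and outside this annulus. Use $G\le1$ in the two outer factors.

- The function $A^1_o$ is supported inside the annulus and has total mass at most $Cn$. On its support, $w\le CR^\eta$.
- The function $A^2_u$ is supported outside the annulus. For $v'$ in its support, $R':=\langle v'-o\rangle\ge R/3$ and $w(v')\le MR'^\eta$. Moreover $|v-v'|\ge cR'/n$ for every $v$ inside.
- Since $\ell(v')\le R'$, (4.2) gives $\sum_{v'}A_u^2(v')R'^{-2A\eta}\lessapprox1$.

With (4.5), we conclude that
$$G(o,u)\lessapprox n^{a+1}R^\eta\sup_{R'\ge R/3}R'^{\,(2A+1)\eta-a}\lessapprox R^{-a+(2A(a+2)+2)\eta}.$$
This is (4.6).

**D. Recovering the full exponent.** Now let $\mathcal H_1$ consist of the large field edges having an endpoint $v$ with $|v|\le|v-x|$, and let $\mathcal H_2$ be the others.

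On the support of $A^1_0$ we have $|v|\le|v-x|+2L$. On the support of $A^2_x$ we have $|v'-x|\le|v'|$. So $\ell$ is comparable to $\langle v\rangle$ on the first support, and equals $\langle v'-x\rangle$ on the second. By (4.6) and (4.2),
$$\sum_vA^1_0(v)w(v)\langle v\rangle^{a/2}\lessapprox1,\qquad\sum_{v'}A^2_x(v')w(v')\langle v'-x\rangle^{a/2}\lessapprox1.\tag{4.7}$$
By (1.4) and (4.5), with the supremum taken over the two supports,
$$G(0,x)\lessapprox\sup_{v,v'}\ \langle v\rangle^{-a/2}\langle v-v'\rangle^{-a}\langle v'-x\rangle^{-a/2}.$$

If $|v-v'|\ge|x|/4$, the middle factor is at most $Cg(x)$. Otherwise, the bounds $|v'|\ge|x|/2$ and $|v-x|\ge|x|/2-L$ give $|v|\ge|x|/4$ and $|v'-x|\ge|x|/4-L$. The product of the two outer factors is then at most $Cg(x)$. In both cases $G(0,x)\lessapprox g(x)$.

Finally, take $x=0$ in the whole construction, so that $\mathcal H_1=\mathcal H$. Sum (1.4) for $G(0,y)$ over $y$, and use (4.5) and (4.7):
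$$\chi_0\le\sum_vA^1_0(v)\chi_v^0\lessapprox\bar\chi.\qquad∎$$

### 4.2 Closing the estimates

Let $C_1$ be given by Proposition 2.1, and let $\Theta_0$ be given by Proposition 4.1 with $C_2=C_1+2$. Neither depends on $\kappa$.

Let $I$ be the set of $\beta<\beta_c\wedge3$ such that
$$\Theta(s)\le2\Theta_0,\qquad\bar b(s)\le\epsilon/2\qquad\text{for all }s\le\beta.\tag{4.8}$$
We have $\Theta(0)=2$ and $\bar b(0)=0$, so $0\in I$. We show that, for small $\kappa$, both bounds improve strictly on $I$. Let $\beta\in I$.

**A. Growth of $\bar\chi$.** By (1.6) and Lemma 3.2, the inequality (2.2) holds if $\kappa$ is small. Proposition 2.1 then gives $\bar G_\beta\le C_1g$.

**B. Improvement of $\Theta$.** By Lemma 3.1, for small $\kappa$ we have $\|G(0,x)\|_q\le C_2g(x)$ and $\|\chi_0\|_q\le C_2\bar\chi$. Proposition 4.1 gives $\Theta(\beta)\le\Theta_0$.

**C. Improvement of $\bar b$.** Let $\beta_*<\beta_c^{\mathrm p}$. For $\beta\le\beta_*$, (H1) and Lemma 1.3 (i) give $\bar b(\beta)\le\epsilon/4$.

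Suppose $\beta>\beta_*$. By (2.2), $\beta-\beta_*\le2/\bar\chi(\beta_*)$. By (1.5) and step A,
$$0\le\bar G_\beta-\bar G_{\beta_*}\le\min\Big(C_1g,\ \frac{2C_1^2\|g\|_{\ell^2}^2}{\bar\chi(\beta_*)}\Big).$$
The right side tends to $0$ in $\ell^2$ as $\bar\chi(\beta_*)\to\infty$. Since $\bar b$ is a bounded quadratic form on $\ell^2$, there is a constant $X_*$, independent of $\kappa$, such that $\bar\chi(\beta_*)\ge X_*$ implies
$$\bar b(\beta)\le\bar b(\beta_*)+\epsilon/12\le\epsilon/3.$$

It remains to choose $\beta_*$. For the pure model, (1.6) and (H1) give $\beta_c^{\mathrm p}<\infty$, and (1.5) then shows that $\chi^{\mathrm p}$ diverges at $\beta_c^{\mathrm p}$. Fix $\beta_*$ with $\chi^{\mathrm p}(\beta_*)\ge2X_*$. By Lemma 1.3 (i), $\bar\chi(\beta_*)\ge X_*$ for small $\kappa$.

The functions $\Theta$ and $\bar b$ are continuous. Hence $I$ is both open and closed in $[0,\beta_c\wedge3)$, and it is the whole interval.

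### 4.3 Proof of the Main Theorem

By §4.2, $\partial_\beta(1/\bar\chi)\le-\frac12$ on $[0,\beta_c\wedge3)$. Since $\bar\chi(0)=1$, this forces $\beta_c\le2$. Integrating from $\beta$ to $\beta_c$ gives the upper bound in 1. The lower bound is (1.5).

The variance bound in 2 follows from Lemma 3.1. The tail bounds in 2 and 3 are those of Proposition 4.1.

The function $G_\beta(0,x)$ is a supremum of continuous nondecreasing functions of $\beta$, so it is left-continuous. The bound in 3 therefore extends to $\beta_c$.

Finally, by the first inequality in (1.1) and Cauchy–Schwarz, the sum in 4 is at most $C\Theta_0^2\sum_ug(u)^2<\infty$. ∎

## 5. Appendix. The pure models

Here $\omega\equiv1$, so that $\bar G=G^{\mathrm p}$ and $b_0=\bar b$. By (1.5), $\beta_c^{\mathrm p}\ge1$.

**Lemma 5.1.** *The nearest-neighbour model satisfies (H1) and (H2) for $d\ge d_0(\delta)$.*

**Proof.** For $\beta<\beta_c^{\mathrm p}$, the infrared bound [FSS] reads
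$$0\le\hat G^{\mathrm p}_\beta\le\frac1{\beta(1-\hat D)}.$$
Thus $\hat D\hat G^{\mathrm p}_\beta$ stays bounded on $\{|\theta|\ge1\}$ as $\beta\uparrow\beta_c^{\mathrm p}$, while $\chi^{\mathrm p}$ diverges. This proves (H2).

Since $\bar b$ is nondecreasing in $\beta$, we may let $\beta\uparrow\beta_c^{\mathrm p}$ in the infrared bound. With the normalized Lebesgue measure on $[-\pi,\pi]^d$,
$$\bar b\le\int\frac{|\hat D|}{(1-\hat D)^2}\le(2d)^{-1/2}\Big(\int(1-\hat D)^{-4}\Big)^{1/2}.$$
The last integral is finite for $d\ge9$. It is nonincreasing in $d$ by Jensen's inequality, because $\hat D$ is an average of $d$ independent cosines. Hence (H1) holds for large $d$. ∎

**Lemma 5.2.** *For $d\ge5$, the spread-out model satisfies (H1) and (H2) for $L\ge L_0(d,\delta)$.*

**Proof.** We have $\hat D(\theta)=O(1/L)$ uniformly on $\{|\theta|\ge1\}$. So (H2) holds with $\beta_0=0$ for large $L$.

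Suppose that $\beta<\beta_c^{\mathrm p}$ and $\bar b(\beta)\le\epsilon$. By (1.6), the inequality (2.2) holds. Steps A–C in the proof of Proposition 2.1 apply with $X_0=1$, and their constants do not involve $L$.

Fix $j$, and use (1.9) with $l=1$, $n=2d-1$ and $b=\beta_j\wedge\beta$. For $i\ge1$ we have $F_i(b)(0)\le N^{j(i+1)}\max D$. With (2.6), this gives
$$\bar b(\beta)=F_1(\beta)(0)\le C_j\max D+C\sum_{k\ge j}(49\,r^{4-d})^k,$$
where $C$ and $C_j$ do not depend on $L$.

Since $r\ge100$ and $d\ge5$, the series converges. Choose $j$, and then $L$, so large that the right side is at most $\epsilon/4$. Then $\bar b$ takes no value in $(\epsilon/4,\epsilon]$. It is continuous and vanishes at $\beta=0$, so (H1) follows. ∎

## References

[Aiz] M. Aizenman, Geometric analysis of $\phi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).

[AF] M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, *J. Stat. Phys.* 44 (1986).

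[AG] M. Aizenman, R. Graham, On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions, *Nucl. Phys. B* 225 (1983).

[Ale] K. S. Alexander, The effect of disorder on polymer depinning transitions, *Comm. Math. Phys.* 279 (2008).

[CCFS] J. T. Chayes, L. Chayes, D. S. Fisher, T. Spencer, Finite-size scaling and correlation lengths for disordered systems, *Phys. Rev. Lett.* 57 (1986).

[DMPS] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

[FSS] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[GM] M. Gallone, V. Mastropietro, Universality in the 2d quasi-periodic Ising model and Harris–Luck irrelevance, *Comm. Math. Phys.* 405 (2024).

[GO] A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, *Ann. Probab.* 39 (2011).

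[Gri] R. B. Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet, *Phys. Rev. Lett.* 23 (1969).

[Har] A. B. Harris, Effect of random defects on the critical behaviour of Ising models, *J. Phys. C* 7 (1974).

[IM] D. Iagolnitzer, J. Magnen, Polymers in a weak random potential in dimension four: rigorous renormalization group analysis, *Comm. Math. Phys.* 162 (1994).

[Leb] J. L. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974).

[Lie] E. H. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980).

[MU] J. Magnen, J. Unterberger, The scaling limit of the KPZ equation in space dimension 3 and higher, arXiv:1702.03122.

[Sak] A. Sakai, Lace expansion for the Ising model, *Comm. Math. Phys.* 272 (2007); Correct bounds on the Ising lace-expansion coefficients, *Comm. Math. Phys.* 392 (2022).

[Sim] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

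[Tal] M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* 81 (1995).

[Ton] F. L. Toninelli, A replica-coupling approach to disordered pinning models, *Comm. Math. Phys.* 280 (2008).
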